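\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Eh}{\mathcal E_h}
\newcommand{\Nh}{\mathcal N_h}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\diiv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Homogenization of parabolic equations with measurable coefficients from a bounded number of solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Owhadi and Zhang showed that, under a Cordes type condition, a parabolic operator in $\R^n$ with coefficients rough in space and time can be homogenized once $n$ of its solutions are known. We treat all bounded, measurable, uniformly elliptic coefficients. Solve the equation $m$ times with Gaussian right hand sides whose law does not depend on the medium, and once with a constant right hand side. On cells of size $h$ in space and $h^2$ in time, any other solution is a linear combination of these, up to a root mean square energy error of order $h^{1-e^{-\gamma m}}$. A coarse time stepping scheme attains this accuracy. Thus a bounded number of solutions gives any order below one, and $O(\log\log(1/h))$ solutions give order one. For $n\ge3$ both statements are optimal, up to the constant $\gamma$, among all spaces with $O(m)$ functions per cell. We also show that a bounded number of solutions determines the whole solution operator, with a uniform rate.
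\end{abstract}

\section{Introduction and main results}

Let $\Omega\subset\R^n$ be a bounded open set, $T>0$ and $\Omega_T:=\Omega\times(0,T)$. For $g\in L^2(\Omega_T)$, write $u=Sg$ for the weak solution of
\begin{equation}\label{pde}
\begin{cases}
Lu:=\partial_tu-\diiv\big(a(x,t)\nabla u\big)=g&\text{in }\Omega_T,\\
u=0&\text{on }\big(\partial\Omega\times(0,T)\big)\cup\big(\Omega\times\{0\}\big).
\end{cases}
\end{equation}
The matrix $a$ is measurable, not necessarily symmetric, and satisfies $\xi\cdot a\xi\ge\lambda|\xi|^2$ and $|a\xi|\le\Lambda|\xi|$ with $\lambda>0$.

Owhadi and Zhang \cite{OZ} considered the $n$ solutions $F$ of $LF=0$ with boundary values $x$. For convex $\Omega$, and under a Cordes type condition on ${}^t\nabla F\,a\,\nabla F$, they proved that $u\circ F^{-1}$ has two space derivatives and one time derivative in $L^2$. From this compensation phenomenon they derived a scheme with mesh size $h$, time step $h^2$ and error of order $h\|g\|_{L^2}$. Their condition restricts the unknown field $\nabla F$, and for $n\ge3$ the map $F$ need not even be invertible. They mention the use of more than $n$ coordinates as an unexplored way out.

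We determine what can be done with $m$ solutions and no condition on $a$ or $\Omega$. Subsection \ref{s11} gives the substitute for the compensation theorem. Subsections \ref{s12} and \ref{s13} use it to homogenize \eqref{pde}. Subsection \ref{s14} shows that the rate is sharp.

After a translation and a parabolic dilation we assume $\Omega_T\subset(0,1)^{n+1}$. Unless stated otherwise, constants depend only on $n,\lambda,\Lambda$. Functions on $\Omega_T$ are extended by zero, $\|\cdot\|_U$ is the norm of $L^2(U)$, and $\|\cdot\|$ is the $L^2$ norm over the whole domain. For $X=(x,t)$ write
\[
d:=n+2,\qquad |X|:=\max\big(|x|_\infty,|t|^{1/2}\big),\qquad Q_r(Z):=\{X:|X-Z|<r\}.
\]
Let $\phi_{r,P}$ be the multilinear hat functions of the grid $\mathcal G_r:=r\Z^n\times r^2\Z$, and set
\[
\Pi_rv:=r^{-d}\sum_{P\in\mathcal G_r}(v,\phi_{r,P})\,\phi_{r,P}.
\]
The coarse scale is $h=2^{-K}$ with $K\ge1$ an integer. Write $\Nh$ for the set of $Z\in\mathcal G_h$ such that $Q_h(Z)$ meets $\Omega_T$.

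\subsection{Compensation without a Cordes condition.}\label{s11}
Let the $\xi_{j,r,P}$ be independent standard Gaussian variables. On $\Omega_T$ define
\begin{equation}\label{sources}
G_0:=1,\qquad G_j:=\sum_{r=1,\frac12,\frac14,\dots}r^{1/2}\sum_{P\in\mathcal G_r}\xi_{j,r,P}\,\phi_{r,P}\quad(1\le j\le m),\qquad F_j:=SG_j .
\end{equation}
The sources $G_j$ depend neither on $a$ nor on $h$. Write $G=(G_0,\dots,G_m)$ and $F=(F_0,\dots,F_m)$. We measure the distance of $u=Sg$ from being locally a linear function of $F$ by
\[
\Eh(g)^2:=\sum_{Z\in\Nh}\min_{c\in\R^{m+1}}\Big(\|\nabla(u-c\cdot F)\|_{Q_h(Z)}^2+h^{-2}\|u-c\cdot F\|_{Q_{2h}(Z)}^2+h^2\|g-c\cdot G\|_{Q_{2h}(Z)}^2\Big).
\]

\begin{Theorem}\label{thm1}
There are $m_*,\gamma,C>0$ such that the following holds for all $m\ge m_*$ and all $h$.
\begin{itemize}
\item[(i)] For every $g\in L^2(\Omega_T)$,
\[
\big(\E\,\Eh(g)^2\big)^{1/2}\le C\,h^{1-e^{-\gamma m}}\|g\|.
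\]
\item[(ii)] With probability at least $1-h$, we have $\Eh(g)\le Ch^{1-C/m}\|g\|$ for all $g$ simultaneously.
\item[(iii)] One can choose a realization of $(G,F)$ for each node $Z$ so that, with this realization in the $Z$-th term of $\Eh$, we have $\Eh(g)\le Ch^{1-e^{-\gamma m}}\|g\|$ for all $g$.
\end{itemize}
\end{Theorem}

\begin{Remark}
The constant $C$ does not depend on $m$. The bounds in (i) and (iii) become $Ch\|g\|$ as soon as $m\ge\gamma^{-1}\log\log(1/h)$. By (ii) and the Borel--Cantelli lemma, for each $\epsilon>0$ one family of $O(1+1/\epsilon)$ solutions almost surely gives the order $1-\epsilon$ for all $g$ and all small $h$.
\end{Remark}

\begin{Remark}\label{smooth}
Suppose that $g$ has an extension to $\R^{n+1}$ with $\|g(\cdot+Y)-g\|\le|Y|^s$ for all $Y$, where $0<s<1/2$. Then $\|g\|$ may be replaced by $C_sh^s$ in all three bounds; see \eqref{key} and \eqref{shift}. So any positive smoothness of $g$ restores order one with bounded $m$.
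\end{Remark}

\subsection{Homogenization in space and time.}\label{s12}
Let $t_l:=\min(lh^2,T)$ and $I_l:=(t_{l-1},t_l)$ for $1\le l\le\lceil T/h^2\rceil$. Let $\varphi_i(x)$ be the hat functions of the nodes $x_i\in h\Z^n$ that do not vanish identically on $\Omega$. Given vectors $c_{i,l}\in\R^{m+1}$, write $U_i:=c_{i,l}\cdot F$ on $\Omega\times I_l$, and
\[
v_c:=\sum_i\varphi_iU_i,\qquad R_c:=a\sum_iU_i\nabla\varphi_i,\qquad f_c:=\sum_i\big(\varphi_i\,c_{i,l}\cdot G-\nabla\varphi_i\cdot a\nabla U_i\big).
\]
The product rule gives, on each $\Omega\times I_l$,
\begin{equation}\label{resid}
Lv_c=f_c-\diiv R_c .
\end{equation}
Start from $v_c(0^-):=0$. At step $l$, find $(c_{i,l})_i$ such that for all $(b_{i,l})_i$
\begin{equation}\label{scheme}
\begin{split}
\big(v_c(t_{l-1}^+)-v_c(t_{l-1}^-),\,v_b(t_{l-1}^+)\big)&+\int_{I_l}\langle\partial_tv_c,v_b\rangle+(a\nabla v_c,\nabla v_b)\,dt\\
&+\int_{I_l}(R_c,R_b)+h^2(f_c-g,f_b)\,dt=\int_{I_l}(g,v_b)\,dt .
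\end{split}
\end{equation}
This is the implicit scheme of \cite{OZ} with a different trial space and an added least squares term. Each step has $m+1$ unknowns per node and couples only neighboring nodes. The matrices do not depend on $g$.

\begin{Theorem}\label{thm2}
For every realization of $G$, the scheme \eqref{scheme} determines a unique function $u_h:=v_c$, and
\[
\max_l\|(u-u_h)(t_l^-)\|_{L^2(\Omega)}+\|\nabla(u-u_h)\|\le C\,\Eh(g).
\]
The same holds if $(G,F)$ depends on the node $(x_i,lh^2)$, as in Theorem \ref{thm1}(iii).
\end{Theorem}

\subsection{Homogenization of an unknown medium.}\label{s13}
Assembling \eqref{scheme} requires $a$. At the price of a lower rate, the data $(G,F)$ suffice. Let $\delta:=h^{1/3}$, and let $g_\delta$ be the restriction of $\Pi_\delta g$ to $\Omega_T$. For $c=(c_Z)_{Z\in\Nh}$ write $w_{ZZ'}:=(c_Z-c_{Z'})\cdot F$, $Q_{ZZ'}:=Q_h(Z)\cap Q_h(Z')$ and
\[
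\mathcal J(c):=\sum_Z\|g_\delta-c_Z\cdot G\|^2_{Q_h(Z)}+\sum_{Z,Z'}\Big(h^{-4}\|w_{ZZ'}\|^2_{Q_{ZZ'}}+h^{-2}\|\nabla w_{ZZ'}\|^2_{Q_{ZZ'}}\Big).
\]
Set $S_hg:=\sum_Z\phi_{h,Z}\,c_Z\cdot F$, where $c$ is the minimizer of $\mathcal J$ of least norm.

\begin{Theorem}\label{thm3}
There is $m=m(n,\lambda,\Lambda)$ such that, for every $a$ and $h$, with probability at least $1-h$,
\[
\|S-S_h\|_{L^2(\Omega_T)\to L^2(\Omega_T)}\le Ch^{1/4}.
\]
In particular the $m+1$ pairs $(G_j,F_j)$ almost surely determine $S$.
\end{Theorem}

\subsection{Optimality.}\label{s14}
We say that a linear space $V\subset L^2(0,T;H^1(\Omega))$ has \emph{local dimension} at most $m$ if its restriction to each cell of $\mathcal G_h$ has dimension at most $m$. The trial space of \eqref{scheme} has local dimension at most $2^n(m+1)$. It is natural to ask whether a better choice of functions would give order one with bounded local dimension. It would not.

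\begin{Theorem}\label{thm4}
Let $n\ge3$. There are $\kappa=\kappa(n)$ and $h_0=h_0(n,\Omega,T)>0$ with the following property. For $h\le h_0$ and $1\le m\le\frac1{10}\log\log(1/h)$, there are a scalar, time independent coefficient $\kappa^{-1}\le a\le\kappa$ and sources $g_1,\dots,g_{2m}$ with $\|g_i\|\le1$ such that every space $V$ of local dimension at most $m$ satisfies
\[
\Big(\frac1{2m}\sum_{i=1}^{2m}\inf_{v\in V}\|\nabla(Sg_i-v)\|^2\Big)^{1/2}\ge h^{1-e^{-5m}}.
\]
\end{Theorem}

\begin{Remark}
The space $V$ may depend on $a$. Since the bound is an average over fixed sources, it also applies to the mean square error of random spaces. In the stated range of $m$, the right hand side is at least $h\exp\sqrt{\log(1/h)}$. Hence, for $n\ge3$ and large enough contrast, the local dimension needed for order one is of the exact order $\log\log(1/h)$.
\end{Remark}

\subsection{Literature and further remarks.}
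Multiplying a few global solutions by a partition of unity \cite{BM} is the basis of multiscale methods with limited global information; see \cite{JEG} for parabolic equations. The analysis of these methods assumes that $u$ is close to a smooth function of the global fields. Theorem \ref{thm1} proves a property of this kind for every medium.

For time independent coefficients, order one is known without a Cordes condition if the supports of the basis functions grow to $\log(1/h)$ layers of cells \cite{MP,MPe}. In the elliptic case one can instead keep the supports fixed and let the local dimension grow \cite{BL,Ma}. The best bound we know of in that direction is $O(\log^{n-1}(1/h))$ functions per cell, which follows from the width estimate of Hauck, Ma and Peterseim \cite{HMP} (they also credit Jin). For coefficients rough in time, Schleu\ss{} and Smetana \cite{SS} construct optimal local spaces and bound the global error by the local ones. Ljung, Maier and M\aa lqvist \cite{LMM} prove order one for a method with global correctors when also $\partial_tg\in L^2(0,T;H^{-1})$, and they control the localization a posteriori.

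Ye \cite{Ye} proved that, for elliptic equations, deterministic methods with bounded supports and bounded local dimension cannot converge uniformly if they see $a$ only on boundedly many layers of cells. He left open what happens when all of $a$ may be used. On Cartesian grids our results show that every order below one is then attainable, and that order one is not when $n\ge3$ and the contrast is large (Remark \ref{elliptic}).

Sch\"afer and Owhadi \cite{SO} recover elliptic solution operators to accuracy $\epsilon$ from $O(\log^{n+1}(1/\epsilon))$ solutions; see also \cite{BHT}. For parabolic operators the count in \cite{BKST} is polynomial in $1/\epsilon$. In Theorem \ref{thm3} the count does not depend on $\epsilon$. That theorem assumes exact data on a grid of size about $\epsilon^4$, and says nothing about noise or arithmetic cost.

Several of our tools are borrowed. Lemma \ref{width} is a form of the determinant argument that bounds the dimension of spaces of harmonic functions of polynomial growth \cite{CM,Li}, which is also used in \cite{HMP}. Lemma \ref{range} is the randomized range finder of \cite{HMT}, applied to local spaces in \cite{BS,CLLW}. The added term in \eqref{scheme} is in the spirit of \cite{HFH}. The counterexample combines the exchange of decay rates between modes, as in examples of non-unique continuation \cite{Mi}, with the stirring of a sphere by linear maps of the torus \cite{BAS}. To our knowledge, the new ingredients are the treatment of all scales by one random field and their grouping into doubly exponential blocks.

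Three questions are not settled here. We do not know the optimal local dimension for $n\le2$. Theorem \ref{thm4} concerns the largest local dimension on a uniform grid, and not its average over cells. We also do not know whether the exponent $C/m$ in Theorem \ref{thm1}(ii) can be improved.

\section{Proofs}

\subsection{Compensation.}

\subsubsection{Local estimates.}
The kernel of $\Pi_\delta$ is symmetric, lies between $0$ and $\delta^{-d}$, has integral one in each variable, and vanishes for $|X-X'|\ge2\delta$. Jensen's inequality therefore gives $\|\Pi_\delta v\|\le\|v\|$ and
\begin{equation}\label{jensen}
\|v-\Pi_\delta v\|^2\le\delta^{-d}\int_{|Y|<2\delta}\|v(\cdot+Y)-v\|^2\,dY,\qquad
\|\Pi_\delta v\|^2\le\delta^{-d}\sum_P(v,\phi_{\delta,P})^2 .
\end{equation}
The adjoint $S^*$ solves the backward problem with coefficient ${}^ta$. We write $Q_r$ for $Q_r(Z)$, where $Z=(x_Z,t_Z)$.

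\begin{Lemma}\label{local}
Let $Z\in\R^{n+1}$, $r>0$, and $u=Sg$ or $u=S^*g$. Set $M:=r^{-1}\|u\|_{Q_{2r}}+r\|g\|_{Q_{2r}}$. Then
\begin{gather}
\sup_{|t-t_Z|\le r^2}\|u(t)\|_{L^2(|x-x_Z|_\infty<r)}+\|\nabla u\|_{Q_r}\le CM,\label{cacc}\\
\|u-\Pi_\delta u\|_{Q_r}\le C\delta M\qquad(0<\delta\le r/4).\label{poinc}
\end{gather}
If $g$ vanishes outside $Q_r$, then
\begin{equation}\label{contr}
\|Sg\|_{Q_r}\le2r^2\|g\|.
\end{equation}
\end{Lemma}

\begin{proof}
By time reversal it suffices to treat $u=Sg$. Take a cutoff $\eta$ supported in $Q_{2r}$ and equal to $1$ on $Q_{3r/2}$, with $r|\nabla\eta|+r^2|\partial_t\eta|\le C$. Testing with $\eta^2u$ gives $\sup_t\|\eta u(t)\|+\|\eta\nabla u\|\le CM$, and hence \eqref{cacc}.

The function $v:=\eta^2u$ lies in $L^2(0,T;H^1_0(\Omega))$ and satisfies $\partial_tv=f+\diiv q$ in $\Omega_T$, where
\[
q=\eta^2a\nabla u,\qquad f=\eta^2g+2\eta u\,\partial_t\eta-2\eta\nabla\eta\cdot a\nabla u .
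\]
The quantities $r\|f\|$, $\|q\|$, $r^{-1}\|v\|$, $\|\nabla v\|$ and $\sup_t\|v(t)\|$ are all at most $CM$. A space shift by $y$ thus changes $v$ by at most $C|y|M$ in $L^2$. For $0<t<t+s<T$,
\[
\|v(t+s)-v(t)\|^2=\int_t^{t+s}\langle\partial_tv(t'),v(t+s)-v(t)\rangle\,dt' .
\]
The integral of this over $t$ is at most $2s(\|f\|\|v\|+\|q\|\|\nabla v\|)\le CsM^2$. The times for which exactly one of $t,t+s$ lies in $(0,T)$ contribute at most $2s\sup_t\|v(t)\|^2$. Hence $\|v(\cdot+Y)-v\|\le C|Y|M$. Since $u-\Pi_\delta u=v-\Pi_\delta v$ on $Q_r$, \eqref{poinc} follows from \eqref{jensen}.

Finally, $\|Sg(t)\|\le\int\|g(s)\|\,ds\le\sqrt2\,r\|g\|$ for all $t$, which gives \eqref{contr}.
\end{proof}

The next lemma says that a fixed number of functions captures any prescribed power of the ratio of scales.

\begin{Lemma}\label{width}
There is $m_0$ such that, for all $Z$, $r>0$ and $\rho=2^k$ with $k\ge1$, some subspace $E\subset L^2(Q_r)$ of dimension at most $m_0$ satisfies
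\[
\dist\big(Sg|_{Q_r},E\big)\le\rho^{-d-6}\|Sg\|_{Q_{\rho r}}\qquad\text{whenever $g=0$ on $Q_{\rho r}$.}
\]
\end{Lemma}

\begin{proof}
Let $\mathcal S_r$ be the closure in $L^2(Q_r)$ of $\{Sg|_{Q_r}:g=0\text{ on }Q_r\}$. The restriction $\mathcal S_{2r}\to\mathcal S_r$ has norm at most one. By \eqref{poinc}, for every $\delta\le r/4$ it is within $C\delta/r$ of an operator of rank at most $C(r/\delta)^d$. Its singular values therefore satisfy $s_j\le C_1j^{-1/d}$.

The restriction $\mathcal R:\mathcal S_{\rho r}\to\mathcal S_r$ is a product of $k$ such operators. Horn's inequality \cite{Ho} states that $\prod_{i\le j}s_i(AB)\le\prod_{i\le j}s_i(A)s_i(B)$ for compact operators. It gives
\[
s_j(\mathcal R)\le\Big(\prod_{i\le j}s_i(\mathcal R)\Big)^{1/j}\le\big(C_1\,(j!)^{-1/(jd)}\big)^k\le\big(C_1(e/j)^{1/d}\big)^k .
\]
Choose $m_0$ with $C_1(e/m_0)^{1/d}\le2^{-d-6}$, and let $E$ be spanned by the first $m_0$ left singular vectors of $\mathcal R$.
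\end{proof}

\subsubsection{The random sources seen from one cell.}
Fix $Z\in\Nh$, so that $\Omega_T\subset Q_2(Z)$. Write $Q:=Q_{2h}(Z)\cap\Omega_T$ and $\mathcal H:=L^2(Q)\times L^2(Q)$. Define the local data and the weighted norm of a source by
\[
Dg:=\big(h^{-2}Sg|_Q,\ g|_Q\big)\in\mathcal H,\qquad N_Z(g)^2:=\int_{\Omega_T}\Big(1+\frac{|X-Z|}h\Big)^{-d-1}g^2\,dX .
\]
The weights have bounded sum over $Z\in\mathcal G_h$, so
\begin{equation}\label{sumN}
\sum_ZN_Z(g)^2\le C\|g\|^2 .
\end{equation}
For $\zeta=(\zeta_{r,P})\in\ell^2$, with the indices of \eqref{sources}, set
\[
A\zeta:=h^{-(d+1)/2}\,D\Big(\sum_{r,P}r^{1/2}\zeta_{r,P}\phi_{r,P}\Big).
\]
Since $\sum_{r,P}r\phi_{r,P}^2\le2$, the operator $A:\ell^2\to\mathcal H$ is Hilbert--Schmidt. For $j\ge1$ we have $DG_j=h^{(d+1)/2}A\xi_j$, where $\xi_j=(\xi_{j,r,P})$.

We prove two facts: $A$ reproduces the local data of every source, and $A$ is close to an operator of small rank.

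\begin{Lemma}\label{repro}
For every $g$ there is $\zeta\in\ell^2$ with $|\zeta|+\|Dg-A\zeta\|\le CN_Z(g)$.
\end{Lemma}

\begin{proof}
Let $f=(f_1,f_2)\in\mathcal H$ and $W:=D^*f=h^{-2}S^*f_1+f_2$. Then
\[
|A^*f|^2=h^{-d-1}\sum_{r,P}r\,(W,\phi_{r,P})^2 .
\]
Let $\A_{-1}:=\emptyset$, $\A_0:=Q_{4h}$ and $\A_j:=Q_{2^{j+2}h}\setminus Q_{2^{j+1}h}$ for $j\ge1$. Let $\delta_j:=2^{j-l}h$, where the integer $l\ge3$ is fixed below. If $\A_j$ meets $\Omega_T$ then $\delta_j\le1$, so $\delta_j$ is one of the scales in \eqref{sources}.

Cover $\A_j$ by boundedly many cylinders of radius $2^{j-1}h$ centered in $\A_j$. Their doubles lie in $\A_j^+:=\A_{j-1}\cup\A_j\cup\A_{j+1}$, and they miss $Q$ if $j\ge1$. Apply \eqref{poinc} to $h^{-2}S^*f_1$ on these cylinders. For $j=0$, use also $\|f_2-\Pi_{\delta_0}f_2\|\le2\|f_2\|$. Together with \eqref{jensen} this yields
\[
\|W\|_{\A_j}^2\le2\delta_j^{-d}\sum_P(W,\phi_{\delta_j,P})^2+C4^{-l}\|W\|^2_{\A_j^+}+C\mathbf 1_{j=0}\|f\|^2 ,
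\]
with $C$ independent of $l$. Multiply by $2^{j(d+1)}$ and sum over the finitely many $j$ for which $\A_j$ meets $\Omega_T$. We have $2^{j(d+1)}\delta_j^{-d}=2^{l(d+1)}h^{-d-1}\delta_j$. For a large fixed $l$ the middle terms are absorbed, and we obtain
\[
\int\Big(1+\frac{|X-Z|}h\Big)^{d+1}W^2\,dX\le C\big(|A^*f|^2+\|f\|^2\big).
\]
Hence $|\langle Dg,f\rangle|=|(g,W)|\le CN_Z(g)(|A^*f|^2+\|f\|^2)^{1/2}$. Apply the Riesz theorem on the closed subspace $\{(A^*f,f):f\in\mathcal H\}$ of $\ell^2\times\mathcal H$. It gives $(\zeta,e)$ of norm at most $CN_Z(g)$ with $\langle Dg,f\rangle=\langle\zeta,A^*f\rangle+\langle e,f\rangle$ for all $f$. This means that $Dg=A\zeta+e$.
\end{proof}

We write $P_E$ for the orthogonal projection onto a subspace $E$.

\begin{Lemma}\label{tail}
For each integer $I\ge1$ there is a subspace $E\subset\mathcal H$ of dimension at most $1+m_0I$ with
\[
\|(1-P_E)A\|_{HS}\le Ch^{-(d+5)2^{-I-1}}.
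\]
\end{Lemma}

\begin{proof}
The square of the left hand side equals $h^{-d-1}\,\E\dist(DG_1,E)^2$. Let $\Gamma$ be the series defining $G_1$, considered on all of $\R^{n+1}$. Then
\begin{equation}\label{incr}
\E|\Gamma(X)-\Gamma(Z)|^2\le C\sum_rr\min\big(1,|X-Z|^2/r^2\big)\le C|X-Z| .
\end{equation}
Set $\rho_1:=2^{\lceil K2^{-I}\rceil}$ and $\rho_{i+1}:=\rho_i^2$. Thus $2\le\rho_1\le2h^{-2^{-I}}$ and $\rho_{I+1}\ge1/h$. On $\Omega_T$ write
\[
G_1=\Gamma(Z)\,G_0+\sum_{i=0}^IG^{(i)},
\]
where $G^{(0)}$ is the restriction of $\Gamma-\Gamma(Z)$ to $Q_{2\rho_1h}$, and $G^{(i)}$ is its restriction to $Q_{2\rho_{i+1}h}\setminus Q_{2\rho_ih}$ for $i\ge1$. By \eqref{incr} and \eqref{contr},
\[
h^{-d-1}\,\E\Big(\|G^{(i)}\|^2+h^{-4}\|SG^{(i)}\|^2_{Q_{2\rho_{i+1}h}}\Big)\le C\rho_{i+1}^{d+5}.
\]
For $i\ge1$ let $E_i$ be the space of Lemma \ref{width} with $r=2h$ and $\rho=\rho_i$. Let $E$ be spanned by $DG_0$ and the spaces $E_i|_Q\times\{0\}$. For $i\ge1$ the source $G^{(i)}$ vanishes on $Q_{2\rho_ih}$, so
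\[
\big(h^{-d-1}\,\E\dist(DG^{(i)},E)^2\big)^{1/2}\le C\rho_i^{-d-6}\rho_{i+1}^{(d+5)/2}=C\rho_i^{-1}.
\]
These terms have a bounded sum. The term $i=0$ contributes at most $C\rho_1^{(d+5)/2}$.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm1}.}

\begin{Lemma}\label{range}
Let $m\ge12$ and $k:=\lfloor m/2\rfloor$. Suppose that $\|(1-P_E)A\|_{HS}\le\tau$ for some $E$ with $\dim E\le k$. Let $Y$ be the operator norm of $(1-P_{E'})A$, where $E'$ is the span of $A\xi_1,\dots,A\xi_m$. Then
\[
\Pp(Y>11\tau t)\le2t^{-m/4}\qquad(t\ge1).
\]
\end{Lemma}

\begin{proof}
Take a $k$-dimensional subspace $V\subset\ell^2$ containing $A^*E$, and set $A_2:=A(1-P_V)$. Then $P_EA_2=0$, so $\|A_2\|_{HS}\le\tau$. Let $\Xi_1$ and $\Xi_2$ have the columns $P_V\xi_j$ and $A_2\xi_j$ respectively. In an orthonormal basis of $V$, $\Xi_1$ is a standard Gaussian $k\times m$ matrix. For $\zeta\in\ell^2$ and $c:=\Xi_1^\dagger P_V\zeta$ we have, almost surely,
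\[
A\zeta-\sum_jc_jA\xi_j=A_2\zeta-\Xi_2c .
\]
Hence $Y\le\tau+\|\Xi_2\|\,\|\Xi_1^\dagger\|$.

By \cite[Proposition 10.4]{HMT}, the pseudoinverse of a standard Gaussian $k\times(k+p)$ matrix with $p\ge4$ has norm larger than $es\sqrt{k+p}/(p+1)$ with probability at most $s^{-p-1}$, for $s\ge1$. So $\Pp(\|\Xi_1^\dagger\|>2es/\sqrt m)\le s^{-m/2}$.

Next, $\|\Xi_2\|_{HS}^2$ is a combination of $\chi^2_m$ variables with nonnegative weights of sum at most $\tau^2$, and $\E(\chi_m^2)^m\le(3m)^m$. The Minkowski and Markov inequalities give $\Pp(\|\Xi_2\|>\sqrt{3m}\,\tau s)\le s^{-2m}$. To conclude, take $s=\sqrt t$ and note that $1+2e\sqrt3<11$.
\end{proof}

Let $I$ be the largest integer with $1+m_0I\le\lfloor m/2\rfloor$, and let $\gamma:=1/(4m_0)$. If $m_*$ is large and $m\ge m_*$, then $I\ge1$ and $(d+5)2^{-I-1}\le e^{-\gamma m}$. By Lemma \ref{tail}, Lemma \ref{range} applies at every node with $\tau:=Ch^{-e^{-\gamma m}}\ge1$. Write $Y_Z$ for the corresponding random variable.

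By \eqref{cacc}, the $Z$-th term of $\Eh(g)^2$ is at most $Ch^2\min_c\|D(g-c\cdot G)\|^2$. Apply Lemma \ref{repro} to $g-\mu G_0$, with $\mu\in\R$. We get
\begin{equation}\label{key}
\Eh(g)^2\le Ch^2\sum_{Z\in\Nh}(1+Y_Z)^2\min_{\mu\in\R}N_Z(g-\mu)^2 .
\end{equation}
Take $\mu=0$ and use \eqref{sumN}.
\begin{itemize}
\item Lemma \ref{range} gives $\E Y_Z^2\le C\tau^2$, which proves (i).
\item There are at most $C_2h^{-d}$ nodes. With $t:=(2C_2h^{-d-1})^{4/m}$, a union bound gives $\max_ZY_Z\le11\tau t\le Ch^{-C/m}$ with probability at least $1-h$. This proves (ii).
\item For each $Z$ the event $Y_Z\le22\tau$ has positive probability. Choosing a realization in it proves (iii).\qed
\end{itemize}

We record one more estimate, which also proves Remark \ref{smooth}. Let $g$ be defined on $\R^{n+1}$. Take $\mu=g(X')$ and average over $X'\in Q_h(Z)$. This gives
\begin{equation}\label{shift}
\sum_Z\min_\mu N_Z(g-\mu)^2\le Ch^{-d}\int_{\R^{n+1}}\Big(1+\frac{|Y|}h\Big)^{-d-1}\|g(\cdot+Y)-g\|^2\,dY .
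\end{equation}

\subsection{Convergence of the scheme.}
We prove Theorem \ref{thm2}. The equations \eqref{scheme} involve $c$ and $b$ only through the triples $(v_c,R_c,f_c)$ and $(v_b,R_b,f_b)$. On the finite dimensional space of such triples on $\Omega\times I_l$, the quadratic form of the system is
\[
\tfrac12\|v_c(t_{l-1}^+)\|^2+\tfrac12\|v_c(t_l^-)\|^2+\int_{I_l}(a\nabla v_c,\nabla v_c)+\|R_c\|^2+h^2\|f_c\|^2\,dt .
\]
It is positive definite, so the triple exists and is unique.

Let $c^*_{i,l}$ be a minimizer in the term $Z=(x_i,lh^2)$ of $\Eh(g)$. On $\Omega\times I_l$ set $e_i:=u-c^*_{i,l}\cdot F$ and $e:=u-v_{c^*}$. Since $\sum_i\varphi_i=1$ on $\Omega$,
\[
e=\sum_i\varphi_ie_i,\qquad R_{c^*}=-a\sum_ie_i\nabla\varphi_i,\qquad g-f_{c^*}=\sum_i\big(\varphi_iLe_i-\nabla\varphi_i\cdot a\nabla e_i\big).
\]
The supports have bounded overlap. Using \eqref{cacc} for the traces, we obtain
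\begin{equation}\label{interp}
\|\nabla e\|^2+h^{-2}\|e\|^2+\|R_{c^*}\|^2+h^2\|g-f_{c^*}\|^2+\sum_l\|e(t_l^-)\|^2\le C\,\Eh(g)^2 .
\end{equation}

Fix a step $N$ and restrict all integrals to $(0,t_N)$. Write $[v]_l:=v(t_l^+)-v(t_l^-)$, with $v(0^-):=0$, and
\[
B(v,\psi):=\sum_{l=1}^N\Big(\big([v]_{l-1},\psi(t_{l-1}^+)\big)+\int_{I_l}\langle\partial_tv,\psi\rangle+(a\nabla v,\nabla\psi)\,dt\Big).
\]
Take $b:=c-c^*$ and $\psi:=v_b$. Since $B(u,\psi)=(g,\psi)$, the scheme gives
\begin{equation}\label{erreq}
B(\psi,\psi)+\|R_b\|^2+h^2\|f_b\|^2=B(e,\psi)-(R_{c^*},R_b)+h^2(g-f_{c^*},f_b).
\end{equation}
The left hand side is at least
\[
\mathcal D^2:=\lambda\|\nabla\psi\|^2+\tfrac12\sum_{l=0}^{N-1}\|[\psi]_l\|^2+\tfrac12\|\psi(t_N^-)\|^2+\|R_b\|^2+h^2\|f_b\|^2 .
\]
By \eqref{resid}, $\partial_t\psi=f_b+\diiv(a\nabla\psi-R_b)$ on each time interval. Integrating by parts in time, we find
\[
B(e,\psi)=-(f_b,e)+(a\nabla\psi-R_b,\nabla e)+(a\nabla e,\nabla\psi)-\sum_{l=1}^{N-1}\big(e(t_l^-),[\psi]_l\big)+\big(e(t_N^-),\psi(t_N^-)\big).
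\]
By \eqref{interp}, the right hand side of \eqref{erreq} is at most $C\Eh(g)\mathcal D$. Hence $\mathcal D\le C\Eh(g)$ for every $N$, and the theorem follows from $u-u_h=e-\psi$. The argument never uses that different nodes share the same $(G,F)$.\qed

\subsection{Unknown medium.}
We prove Theorem \ref{thm3}. Apply \eqref{poinc} with $r=4$ to $S^*f$. By duality and the symmetry of $\Pi_\delta$,
\[
\|S(g-g_\delta)\|\le C\delta\|g\|.
\]
Write $v:=S_hg$, $U_Z:=c_Z\cdot F$ and $\phi_Z:=\phi_{h,Z}$. Then $v(0)=0$ and
\[
Lv-g_\delta=\sum_Z\Big(\phi_Z(c_Z\cdot G-g_\delta)+U_Z\partial_t\phi_Z-\nabla\phi_Z\cdot a\nabla U_Z\Big)-\diiv\Big(a\sum_ZU_Z\nabla\phi_Z\Big).
\]
The derivatives of $\sum_Z\phi_Z$ vanish. On each cell we may therefore replace $U_Z$ by $w_{ZZ'}$ inside the two sums, where $Z'$ is a fixed vertex of the cell. Both sums then have $L^2$ norm at most $C\mathcal J(c)^{1/2}$, and the energy estimate gives $\|v-Sg_\delta\|\le C\mathcal J(c)^{1/2}$. Comparing $c$ with the minimizers in $\Eh(g_\delta)$ gives $\mathcal J(c)^{1/2}\le Ch^{-1}\Eh(g_\delta)$.

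We have $\|\nabla\Pi_\delta g\|\le C\delta^{-1}\|g\|$ and $\|\partial_t\Pi_\delta g\|\le C\delta^{-2}\|g\|$. So a shift by $Y$ changes $\Pi_\delta g$ by at most $C\min(1,|Y|/\delta)\|g\|$, and the right hand side of \eqref{shift} for $\Pi_\delta g$ is at most $C(h/\delta)\|g\|^2$. On the event used to prove Theorem \ref{thm1}(ii), \eqref{key} now yields
\[
\|Sg-S_hg\|\le C\big(\delta+h^{-C/m}(h/\delta)^{1/2}\big)\|g\|\le Ch^{1/3-C/m}\|g\|
\]
for all $g$. Choose $m$ with $C/m\le1/12$. The last assertion follows from the Borel--Cantelli lemma.\qed

\subsection{Optimality.}
We prove Theorem \ref{thm4}. We build a medium with $k:=2m$ exactly decoupled modes near a singular set. The modes take turns being the one that decays slowly, and each turn is ten times shorter than the previous one on a logarithmic scale. In this subsection $C$ and $c_0>0$ may depend on $n,\Omega,T$, and $h$ is small.

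\subsubsection{The medium.}
Write $x=(x',x'')\in\R^3\times\R^{n-3}$. There is $r_0=r_0(\Omega)>0$ such that, for all small $h$, some center $x_*$ of a cell of $h\Z^n$ satisfies $\{|x'-x_*'|\le r_0,\ |x''-x''_*|\le r_0\}\subset\Omega$. Define $s_*$ by $r_0e^{-s_*}=h/2$. Choose $0=s_1<\dots<s_{k+1}=s_*$ so that the lengths $\ell_j:=s_{j+1}-s_j$ satisfy $\ell_{j+1}=\ell_j/10$. For small $h$ and $m$ in the stated range,
\begin{equation}\label{lengths}
\ell_j\ge\ell_k\ge9\cdot100^{-m}s_*\ge8\cdot100^{-m}\log(1/h)\ge1 .
\end{equation}
Set $\beta(s):=j$ on $[s_j,s_{j+1})$ and $\beta(s):=k$ for $s\ge s_*$.

Let $\Sigma$ be the quotient of the torus $\R^2/2\pi\Z^2$ by $\theta\mapsto-\theta$. It consists of two squares glued along their boundaries. It is thus a piecewise linear sphere, and there is a bi-Lipschitz map $\Theta$ from $\Sigma$ onto the unit sphere of $\R^3$. On $(0,\infty)\times\Sigma$ consider the quadratic form
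\[
\mathcal B[v]:=\int e^{-s}\Big((\partial_sv)^2+\tfrac5{16}\big((\partial_1v)^2+(\partial_2v-\beta(s)\partial_1v)^2\big)\Big)\,ds\,d\theta .
\]
Its ellipticity ratio in these coordinates grows with $k$. We remove this growth by a change of variables.

The shear $H(\theta):=(\theta_1+\theta_2,\theta_2)$ induces a piecewise linear homeomorphism of $\Sigma$ that preserves area and orientation. Every orientation preserving piecewise linear homeomorphism of a sphere is piecewise linearly isotopic to the identity \cite{Gu}. So we can fix a bi-Lipschitz homeomorphism $(s,\theta)\mapsto(s,H_s\theta)$ of $[0,1]\times\Sigma$ with $H_0=\mathrm{id}$ and $H_1=H$. Where $\beta(s)=j$, define
\[
\Phi(s,\theta):=x_*'+r_0e^{-s}\,\Theta\big(H_{\min(s-s_j,1)}H^{j-1}\theta\big).
\]
By \eqref{lengths}, $\Phi$ is a locally bi-Lipschitz homeomorphism onto the punctured ball $0<|x'-x_*'|<r_0$.

The substitution $\theta\mapsto H^{j-1}\theta$ preserves area and turns $(\partial_1,\partial_2-j\partial_1)$ into $(\partial_1,\partial_2-\partial_1)$. The maps $H_s$ and $\Theta$ do not depend on $j$. Hence the Jacobian of $\Phi$ is comparable to $r_0^3e^{-3s}$, and
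\[
r_0\,\mathcal B[V\circ\Phi]=\int\nabla V\cdot a'\nabla V\,dx'
\]
for a symmetric measurable matrix $a'(x')$ with \emph{absolute} ellipticity constants. Set $a':=\mathrm{Id}$ outside the ball, and $a:=a'\oplus\mathrm{Id}_{n-3}$. We pass to a scalar coefficient at the end.

\subsubsection{The solutions.}
Define $\alpha_l>0$ by $\alpha_l^2+\alpha_l=\frac5{16}(1+l^2)$. Then $\alpha_0=1/4$, the sequence increases, and $\alpha_l\le l$ for $l\ge1$. For $1\le i\le k$, the function $\omega_i:=\cos(\theta_1+i\theta_2)$ is well defined on $\Sigma$. A product $y(s)\omega_i(\theta)$ solves the Euler--Lagrange equation of $\mathcal B$ on $s>s_i$ if
\[
y''-y'=(\alpha_{\beta-i}^2+\alpha_{\beta-i})\,y .
\]
We take $y_i(s):=\exp(-\int_{s_i}^sp)$, where $p=\alpha_{k-i}$ for $s\ge s_k$, and where $p$ is continued backward by $p'=p^2+p-\alpha_{\beta-i}^2-\alpha_{\beta-i}$.

On $[s_j,s_{j+1}]$ with $j\ge i$, the difference $z:=p-\alpha_{j-i}$ solves $z'=z(z+2\alpha_{j-i}+1)$. By backward induction on $j$, we have $z\ge0$ and $z'\ge z$. So $p$ is nondecreasing, $1/4\le p\le k$, and $\int_{s_j}^{s_{j+1}}z\le z(s_{j+1})\le k$. Therefore
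\begin{equation}\label{decay}
-\log y_i(s_*)\le\ell_i\Big(\frac14+\sum_{l\ge1}l\,10^{-l}\Big)+k^2\le\frac38\ell_i+k^2 .
\end{equation}

Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Define $V_i$ by $V_i\circ\Phi:=\chi(s-s_i)y_i(s)\omega_i(\theta)$. It is bounded by one and has finite energy. Points have zero capacity in $\R^3$, so $V_i$ is in $H^1_0$ of the ball and $\diiv(a'\nabla V_i)$ has no singular part at $x_*'$. This divergence is supported in the shell $s_i\le s\le s_i+1$, where it is bounded by $Cke^{2s_i}$. The shell has volume at most $Ce^{-3s_i}$, so
\[
\|\diiv(a'\nabla V_i)\|_{L^2(\R^3)}\le Cke^{s_i/2}.
\]
Let $\psi(x'')$ be a smooth cutoff supported in $|x''-x_*''|<r_0$ and equal to $1$ on $|x''-x_*''|\le r_0/2$. If $n=3$, take $\psi=1$. Set
\[
u_i:=\frac{t\,\psi(x'')V_i(x')}{C_3\,k\,e^{s_i/2}},\qquad g_i:=Lu_i .
\]
For a suitable constant $C_3$ we have $\|g_i\|\le1$, and $u_i=Sg_i$.

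\subsubsection{The lower bound.}
The $\omega_i$ are orthogonal eigenfunctions of the angular part of $\mathcal B$. So the $V_i$ are orthogonal for the energy of the ball $|x'-x_*'|<h/2$, which is the set $s>s_*$. The energy of $V_i$ there is at least $c_0e^{-s_*}y_i(s_*)^2$. By \eqref{decay} and $s_*-s_i\ge\ell_i$,
\[
e^{-s_*}y_i(s_*)^2\,k^{-2}e^{-s_i}\ge e^{-2s_*}k^{-2}e^{\ell_i/4-2k^2}\ge c_0\sigma^2,\qquad\sigma:=h\,k^{-1}e^{\ell_k/8-k^2}.
\]
There are at least $c_0h^{1-n}$ cells $\mathcal C$ of $\mathcal G_h$ that meet $\{x'=x_*'\}$ and on which $\psi=1$ and $T/2\le t\le T$. The section of each by $\{x'=\text{const}\}$ has measure $h^{n-1}$. On each of them,
\begin{equation}\label{gram}
\Big\|\sum_ib_i\nabla Sg_i\Big\|^2_{\mathcal C}\ge c_0h^{n-1}\sigma^2|b|^2\qquad\text{for all }b\in\R^k .
\end{equation}

By the theorem of Marino and Spagnolo \cite{MS}, $a$ is a $G$-limit of scalar coefficients with values in $[\kappa^{-1},\kappa]$, where $\kappa$ depends only on $n$ and the ellipticity constants of $a$. The corresponding solutions of \eqref{pde} converge weakly in $L^2(0,T;H^1_0(\Omega))$ \cite{Sp}. We use weak lower semicontinuity, the compactness of the unit sphere of $\R^k$, and the finiteness of the number of cells. They show that \eqref{gram} holds with $c_0/2$ for one of these scalar coefficients, which we now take as $a$.

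Let $V$ have local dimension at most $m$, and let $E_{\mathcal C}:=\{\nabla v|_{\mathcal C}:v\in V\}$. The vectors $b\in\R^{2m}$ for which $\sum_ib_i\nabla Sg_i$ is orthogonal to $E_{\mathcal C}$ in $L^2(\mathcal C)$ form a space of dimension at least $m$. Computing a Hilbert--Schmidt norm in a basis adapted to this space, we get from \eqref{gram}
\[
\sum_{i=1}^{2m}\dist\big(\nabla Sg_i|_{\mathcal C},E_{\mathcal C}\big)^2\ge\tfrac12\,m\,c_0h^{n-1}\sigma^2 .
\]
Summing over the cells shows that the left hand side in Theorem \ref{thm4} is at least $\sigma/C$.

Finally, $100^{-m}\ge1.4\,e^{-5m}$ for $m\ge1$, and $e^{-5m}\log(1/h)\ge\sqrt{\log(1/h)}$ in the stated range. By \eqref{lengths},
\[
\log(\sigma/h)\ge e^{-5m}\log(1/h)+0.4\sqrt{\log(1/h)}-k^2-\log k .
\]
Since $k\le\log\log(1/h)$, this gives $\sigma/C\ge h^{1-e^{-5m}}$ for small $h$.\qed

\begin{Remark}\label{elliptic}
Both bounds on the local dimension hold for the elliptic problem $-\diiv(a(x)\nabla U)=f$, $U\in H^1_0(\Omega)$. For the lower bound, drop the factor $t$ from $u_i$. For the upper bound, take $T=1$, $u=tU$ and $g=U+tf$, and use the functions of Theorem \ref{thm1}(iii) on the single interval $I_l$ ending at $t=1/2$ (with $h\le1/4$). On that level, $\sum_ZN_Z(g)^2\le Ch^2\|f\|^2_{L^2(\Omega)}$. The proofs of \eqref{key} and \eqref{interp} then give $\|\nabla e\|_{\Omega\times I_l}\le Ch^{2-e^{-\gamma m}}\|f\|_{L^2(\Omega)}$. Averaging over $I_l$, we find $m+1$ functions per node, each supported in the support of $\varphi_i$, whose span approximates every $U$ in $H^1_0(\Omega)$ to within $Ch^{1-e^{-\gamma m}}\|f\|_{L^2(\Omega)}$.
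\end{Remark}

\end{document}
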